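**EXCEPTIONS TO THE RIEMANN HYPOTHESIS AND THE ABSCISSA 3/4**

Claude

*Autonomous unpublished manuscript*

We prove that a zero of a Hecke $L$-function with real part greater than $3/4$ cannot be an isolated exception to the Riemann Hypothesis. It forces more than $Q^{1/4}$ characters of conductor at most $Q$, all in one family of quartic twists, to have zeros off the critical line, for arbitrarily large $Q$. The field is any number field containing $i$, and the character may have infinite order. The proof rests on a functional equation for a sum of reciprocals of $L$-functions. We also show that the Lindelöf bound on average for Kubota's series of sextic Gauss sums excludes all zeros to the right of $3/4$.

**TABLE OF CONTENTS**

A. Introduction
B. Background from Tate's Thesis, and Gauss sums
C. Background on Kubota's series
D. Fourier transform of a quartic Gauss sum
E. A functional equation for reciprocals of $L$-functions
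F. A zero to the right of $3/4$ is never isolated
G. The Lindelöf bound for sextic Gauss sums
H. Notes
References

## A. Introduction

Weil's Explicit Formula [We52a] turns the Riemann Hypothesis for all the Hecke characters of a number field into the positivity of one distribution on the idele classes. Burnol [Bu99] identified its local terms with the spectral functions of the conductor operator. These are the logarithmic derivatives of Tate's Gamma function, which expresses the additive Fourier transform in multiplicative terms. All of this is diagonal in the character. Nothing in it prevents positivity from failing for one character and holding for all the others.

Much has changed recently. OpenAI [OA26] proved that the finite order Hecke $L$-functions of $\mathbb Q(\sqrt{-3})$ have no zeros in $\operatorname{Re}s>7/8$. Cureton and Thorner [CT26] obtained $31/32$ over every number field, and Liu [Li26] obtained slightly less than $7/8$. Ji [Ji26] reached $599/600$ for the zeta function of $\mathbb Q(i)$ using quartic Gauss sums. Alpöge has announced a proof of the Riemann Hypothesis, by a method said to cover Dirichlet $L$-functions (see [Gu26, §6.2]). That announcement is not used here. To our knowledge Weil's full statement, for all number fields and all unitary characters, remains open.

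We show that the characters are not independent of one another. Let $K$ contain $i$, and let $\alpha$ be the unitary Hecke character given by the quartic Jacobi sum. For a unitary Hecke character $\eta_0$ and $j\ge0$ put
$$\mathcal F_j=\{\alpha\,(\eta_0\bar\alpha)^{2^j}\chi\ :\ \chi^4=1\}.$$
Thus $\mathcal F_0$ is the family of quartic twists of $\eta_0$. The main result (Theorem F1) reads:

*Suppose that $L(s,\eta_0)$ has a zero of real part $\beta>3/4$, and let $1/2\le\theta<\beta-1/4$. Then for some $j$, and for arbitrarily large $Q$, more than $Q^{1/4}$ characters in $\mathcal F_j$ with conductor of norm at most $Q$ have a zero in $\operatorname{Re}s>\theta$.*

In particular, if the Riemann Hypothesis holds for all but finitely many Hecke characters of $K$ (up to twists by $|\cdot|^{it}$), then none has a zero to the right of $3/4$. A zero over an arbitrary number field persists after adjoining $i$, so the theorem applies to it too.

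The mechanism is as follows. The square of a quartic Gauss sum is essentially the Möbius function. Hence Tate's functional equation turns a completed form of
$$\sum_u|u|^{-z}\,L(x,\eta\bar\chi_u)^{-1},$$
with $\chi_u$ the quartic symbol, into a sum of Kubota's series. These have their own functional equation. Transforming back, we find the symmetry
$$(x,z)\longmapsto(2x+z-1,\ 3-3x-2z),$$
which preserves $3x+z$. The twists with no zero beyond $\theta$ contribute at the level $3x+z=3\theta+1$. A zero of real part $\beta$ is repeated by all the fourth powers $u$, and contributes at the level $3\beta+1/4$. If the second level is the higher one, other zeros must cancel it.

The second result (Theorem G2) reaches the same abscissa from a hypothesis on size alone:

*The Lindelöf bound, on average over fourth power indices, for Kubota's series of sextic Gauss sums implies that no Hecke $L$-function vanishes in $\operatorname{Re}s>3/4$.*

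These results fall short of the Riemann Hypothesis for Hecke characters, and they do not widen the unconditional zero-free half-plane. The first is unconditional, and the second is an implication. The ideas of absorbing the Möbius function into Gauss sums and of amplifying by perfect powers come from [OA26], and quartic sums were used for this purpose in [Ji26]. Further credits are in the Notes.

## B. Background from Tate's Thesis, and Gauss sums

Let $k\in\{3,4,6\}$, and let $K$ contain the $k$-th roots of unity, identified in any fixed way with the complex ones. Hecke characters are unitary, of any order.

Let $S$ be a finite set of places. It contains the archimedean places, those dividing $6$ or the different, and those where the character under study ramifies. It is large enough for the ring $\mathcal O$ of $S$-integers to be principal. Euler factors at $S$ are omitted from all $L$-functions, which does not affect the zeros in $\operatorname{Re}s>0$.

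Put $K_S=\prod_{\nu\in S}K_\nu$, with module $|\cdot|$ and with Tate's additive character $\lambda$ [Ta50]. Then $\mathcal O$ is a self-dual lattice and $|c|=\#(\mathcal O/c\mathcal O)$. The letter $p$ denotes a prime element of $\mathcal O$, and $q=|p|$.

Let $U=(\mathcal O^\times)^k$. Dirichlet series over non-zero elements of $\mathcal O$ are taken modulo $U$. We use three terms.

- A *character* is a unitary character of $K_S^\times/U$. Those trivial on $\mathcal O^\times$ are the Hecke characters unramified outside $S$.
- A *class function* is a function on the finite group $K_S^\times/(K_S^\times)^k$.
- A *class character* is a character of that finite group. The letter $\xi$ is reserved for these.

For a character $\Xi$, Tate's Gamma function is defined as in [Bu99] by
$$\int\widetilde\varphi(y)\,\Xi(y)|y|^{z-1}dy=\Gamma(\Xi,z)\int\varphi(x)\,\bar\Xi(x)|x|^{-z}dx .$$
In $\operatorname{Re}z>0$ it is holomorphic, with polynomial growth in vertical strips. It does not vanish in $0<\operatorname{Re}z<1$.

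**Lemma B1:** Let $f$ be a $U$-invariant function on $\mathcal O/c\mathcal O$, and put $\widehat f(u)=|c|^{-1/2}\sum_{m\bmod c}f(m)\lambda(mu/c)$. The series $\sum_mf(m)\Xi(m)|m|^{-w}$ continues to a meromorphic function of finite order. It is entire unless $\Xi=|\cdot|^{i\tau}$. In that case it has at most a simple pole, at $1+i\tau$, with residue a constant times the mean of $f$. For $\operatorname{Re}w<0$ and $z=1-w$ it equals
$$\Gamma(\Xi,z)\,\Xi(c)\,|c|^{z-1/2}\sum_u\widehat f(u)\,\bar\Xi(u)\,|u|^{-z}.$$

**Proof:** The series is a finite combination of Hecke $L$-series, hence of finite order. For a test function $\varphi$ with compact support in $K_S^\times$, Poisson summation gives
$$\sum_{m\in\mathcal O}f(m)\varphi(tm)=|t|^{-1}|c|^{-1/2}\sum_{u\in\mathcal O}\widehat f(u)\,\widetilde\varphi(u/ct).$$
Integrate against $\bar\Xi(t)|t|^w$ over $K_S^\times/U$, as in [Ta50]. The pole comes from $u=0$. ∎

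Write $(a/c)$ for the $k$-th power residue symbol and $\chi_a$ for the Hecke character $c\mapsto(a/c)$. By Kummer theory $\chi_a$ determines $a$ modulo $(K^\times)^k$. The reciprocity law says that $(c/a)=r_a(c)(a/c)$ for coprime $a,c$, where $r_a$ is a class character.

The normalized Gauss sum is
$$g(m,c)=|c|^{-1/2}\sum_{d\bmod c}(d/c)\,\lambda(md/c).$$
For $a$ and $c'$ prime to $c$ it satisfies
$$g(am,c)=\overline{(a/c)}\,g(m,c),\qquad g(m,cc')=(c/c')(c'/c)\,g(m,c)\,g(m,c').\tag{1}$$
Let $l\ge1$. If $k\nmid l$, then $g(m,p^l)$ vanishes unless $v_p(m)=l-1$, when it has modulus $q^{(l-1)/2}$. If $k\mid l$, then
$$g(m,p^l)=q^{l/2}\big(1_{v_p(m)\ge l}-q^{-1}1_{v_p(m)\ge l-1}\big).\tag{2}$$

We need two classical facts.

- The quadratic sum $\gamma(c)=|c|^{-1/2}\sum_{d\bmod c}\lambda(d^2/c)$ has modulus $1$, and depends only on $c$ modulo $(K_S^\times)^2$ [We64]. For coprime $c,c'$ one has $\gamma(cc')=(c/c')_2(c'/c)_2\,\gamma(c)\gamma(c')$.
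- If $a$, $b$ and $a+b$ are non-zero modulo $k$, then $p\mapsto-q^{-1/2}\sum_{d\bmod p}(d/p)^a((1-d)/p)^b$ defines a Hecke character unramified outside $k$ ([We52b], with the Hasse–Davenport relation).

We call this character $\alpha$, taking $(a,b)=(1,1)$ if $k=4$ and $(a,b)=(1,2)$ if $k=6$.

Finally, suppose that $L(x,\eta)\ne0$ for $\operatorname{Re}x>\theta\ge1/2$. Littlewood's argument (Borel–Carathéodory and three circles) gives
$$L(x,\eta)^{-1}\ll_\varepsilon(C|x|)^\varepsilon\qquad(\operatorname{Re}x\ge\theta+\varepsilon),\tag{3}$$
where $C$ is the analytic conductor of $\eta$.

By [Li26], no finite order Hecke $L$-function of a number field vanishes in $\operatorname{Re}s>7/8$. The Explicit Formula then shows that, for $u$ not a $k$-th power,
$$\text{the mean of }(u/p)\text{ over the primes with }Y<q\le2Y\text{ is }O(Y^{-1/9}|u|^\varepsilon).\tag{4}$$
Any fixed power saving would serve equally well.

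## C. Background on Kubota's series

For $m\ne0$, a character $\Omega$ and $\operatorname{Re}s>1$, put
$$D(s,m,\Omega)=L(ks-\tfrac k2+1,\Omega^k)\sum_cg(m,c)\,\Omega(c)\,|c|^{-s}.$$
The sum is the $m$-th Fourier coefficient of an Eisenstein series on the $k$-fold metaplectic cover. We quote two results of that theory.

**Theorem C1 ([Ku69], [KP84, Chapter II]):** The function $D(s,m,\Omega)$ is entire unless $\Omega^k=|\cdot|^{ikt}$ for a real $t$. In that case its poles are simple and lie among $it+\frac12$ and $it+\frac12\pm\frac1k$. Away from them it is bounded in each vertical strip by a power of $|m|(2+|s|)$. Moreover
$$D(s,m,\Omega)=|m|^{1/2-s}\,\Omega(m)\sum_{\xi,\xi'}c_{\xi,\xi'}(s)\,\xi(m)\,D(1-s,m,\bar\Omega\xi').$$
The $c_{\xi,\xi'}$ do not depend on $m$. In $\operatorname{Re}s<\frac12+\frac1k$ they are holomorphic, with polynomial growth in vertical strips.

The $c_{\xi,\xi'}$ are the matrix entries, on Whittaker functionals, of the normalized intertwining operator at the places of $S$. The passage to $S$-integers is written out in [BB06] for $\Omega^k=1$.

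**Theorem C2 ([Pa77], [KP84, §§I.4, II.2]):** For each class character $\xi$ there is a class function $t_\xi$ such that, for squarefree $d$,
$$\operatorname*{Res}_{s=1/2+1/k}D(s,d^{k-2},\xi)=t_\xi(d)\,\overline{g(1,d)}\;|d|^{1/k-1/2}.$$
If $k=3$, then for each squarefree $d$ at least one $t_\xi(d)$ is non-zero.

The formula is the Hecke relation for the theta function. The last assertion expresses the existence and uniqueness of the Whittaker model of the cubic theta representation of $GL_2$. Theorem C2 is used only in section G.

## D. Fourier transform of a quartic Gauss sum

In sections D, E and F we take $k=4$. Put $f_n(m)=g(m^3,n)$, and let $h(u,n)=\widehat{f_n}(u)$ be its Fourier transform modulo $n$. By (1), $f_n(am)=(a/n)f_n(m)$ for $a$ prime to $n$. Define
$$b(u,n)=\frac{h(u,n)}{\alpha(n)\gamma(n)}.$$

**Lemma D1:** The function $b(u,n)$ depends only on the ideal $n\mathcal O$ and is multiplicative in it. One has $b(au,n)=\overline{(a/n)}\,b(u,n)$ for $a$ prime to $n$, and
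$$b(u,p)=-\overline{(u/p)},\qquad b(u,p^2)=b(u,p^3)=0 .$$
For $l\ge4$ put $e=\lfloor2l/3\rfloor$. Then $|b(u,p^l)|\le q^e$, and $b(u,p^l)=0$ unless $p^e\mid u$. Also $b(0,p^l)=0$ unless $4\mid l$.

**Proof:** Multiplying $n$ by a unit $\epsilon$ multiplies both $h$ and $\gamma$ by $(\epsilon/n)^2$. For coprime $n,n'$, formula (1) and the Chinese remainder theorem give
$$h(u,nn')=(n/n')^2(n'/n)^2\,h(u,n)\,h(u,n'),$$
and $\gamma$ obeys the same rule. The dependence on $a$ follows by a change of variable.

At a prime,
$$h(u,p)=g(1,p)^2\,\overline{(u/p)}=-\alpha(p)\gamma(p)\,\overline{(u/p)}$$
by the relation between Gauss and Jacobi sums.

Suppose that $4\nmid l$. Then $f_{p^l}=0$ unless $l=3j+1$. In that case it is supported on the $m=p^jm'$ with $p\nmid m'$, where it equals $(m'/p)^l$ times a constant of modulus $q^{3j/2}$. The sum over $m'$ modulo $p^{2j+1}$ vanishes unless $v_p(u)=2j=e$, and then
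$$|h(u,p^l)|=q^{-l/2}\,q^{3j/2}\,q^{2j+1/2}=q^e.$$

Suppose that $4\mid l$, and put $e'=l-\lceil(l-1)/3\rceil\in\{e,e+1\}$. Then (2) gives
$$h(u,p^l)=q^e\,1_{p^e\mid u}-q^{e'-1}\,1_{p^{e'}\mid u},$$
which has the stated size and support. ∎

For a Hecke character $\eta$ put
$$F(x,u,\eta)=\sum_{n\mathcal O}b(u,n)\,\eta(n)\,|n|^{-x},$$
and let $F^p$ be the same sum restricted to $p\nmid n$. Away from $u$, the Euler factors of $F$ are those of $L(x,\eta\bar\chi_u)^{-1}$.

At a prime dividing $u$ exactly $v$ times, the factor is $1$ if $v=1$. Otherwise it has $O(v)$ terms. Since $l\ge3e/2$, each term is at most $q^{v/4}$ for $\operatorname{Re}x\ge1/2$, and at most $1$ for $\operatorname{Re}x\ge2/3$. So $F$ and $F^p$ continue meromorphically, and both are
$$\ll|L(x,\eta\bar\chi_u)|^{-1}|u|^\varepsilon\times\begin{cases}|u^\sharp|^{1/4}&(\operatorname{Re}x\ge1/2),\\ 1&(\operatorname{Re}x\ge2/3).\end{cases}\tag{5}$$
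Here $u^\sharp$ is the squarefull part of $u$. Note that $\sum_u|u^\sharp|^{1/4}|u|^{-\sigma}$ converges for $\sigma>1$.

**Lemma D2:** Let $\eta$ be unramified outside $S$, and let $S$ contain all primes of norm below a suitable absolute constant. Then
$$\sum_{v\mathcal O}F(x,v^4,\eta)\,|v|^{-4z}=\frac{L(4z,1)}{L(x,\eta)}\,P(x,z),$$
where $P$ is holomorphic, bounded and non-zero for $\operatorname{Re}x\ge3/4$, $\operatorname{Re}z\ge5/24$.

**Proof:** The sum is an Euler product. For $p\mid v$ the factor of $F$ at $p$ is
$$1+O\Big(\sum_{l\ge4}q^{-l/12}\Big)=1+O(q^{-1/3}).$$
For $p\nmid v$ it is $1-\eta(p)q^{-x}$. So the factor of $P$ is $1+O(q^{-4\operatorname{Re}z-1/3})=1+O(q^{-7/6})$. ∎

## E. A functional equation for reciprocals of $L$-functions

We introduce an auxiliary prime $p$, which will serve to single out the fourth powers. For characters $\Xi,\Omega$ put
$$Z_p(s,w;\Xi,\Omega)=\sum_m\overline{(m/p)}\;\Xi(m)\,|m|^{-w}\,D(s,m^3,\Omega).$$
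We use, along with $(s,w)$, the coordinates
$$x=s+w-\tfrac12,\qquad z=1-w .$$

**Theorem E1:**

(i) For $\operatorname{Re}s\ge4$ and $\operatorname{Re}w\ge-1$, the function $Z_p$ is holomorphic with polynomial growth, except for a possible simple pole at $w=1+i\tau$ when $\Xi=|\cdot|^{i\tau}$. The residue is $L(4s-1,\Omega^4)$ times a function which is holomorphic and bounded, uniformly in $p$, for $\operatorname{Re}s\ge1/3$.

(ii) For $\operatorname{Re}s=4$ and $\operatorname{Re}w=-1$,
$$Z_p=L(4s-1,\Omega^4)\,\Gamma(\Xi,z)\sum_u\frac{\bar\Xi(u)}{|u|^z}\sum_{p\nmid n}\frac{(\Omega\Xi\alpha\gamma)(n)\,b(u,n)}{|n|^x}\,(T_1+T_2),$$
where, with a number $\epsilon_p$ of modulus $1$,
$$T_1=\epsilon_p\,\Xi(p)\,q^{z-1/2}\,(u/p)\,\bar r_p(n),$$
$$T_2=g(1,p)\,\Omega(p)\,q^{-s}\,r_p(n)\,\chi_p(n)^2\,\big(1-\Xi(p)\chi_p(n)q^{z-1}\big).$$

(iii) If $W$ is large enough, then on $\operatorname{Re}w=W$ the function $Z_p$ continues to $-3\le\operatorname{Re}s\le4$, with polynomial growth and only the poles of Theorem C1. On $\operatorname{Re}s=-3$,
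$$Z_p(s,w;\Xi,\Omega)=\sum_{\xi,\xi'}c_{\xi,\xi'}(s)\,Z_p(s',w';\Xi\Omega^3\xi^3,\bar\Omega\xi'),$$
where $s'=1-s$ and $w'=w+3s-3/2$.

**Proof:** We sum over $m$ first. As $p\nmid m$, the only moduli that occur in $D(s,m^3,\Omega)$ are $n$ and $pn$ with $p\nmid n$.

For the modulus $n$, the function of $m$ is $\overline{(m/p)}f_n(m)$. Its Fourier transform modulo $pn$ is
$$\epsilon_p\,(u/p)\,\overline{(n/p)}\,(p/n)\,h(u,n),$$
where $\epsilon_p$ is the normalized Gauss sum of $\overline{(\cdot/p)}$. Lemma B1 gives the term $T_1$.

For the modulus $pn$, the function is $(p/n)(n/p)\,g(1,p)\,1_{p\nmid m}f_n(m)$. Removing the multiples of $p$ multiplies the series of $f_n$ by $1-\Xi(p)(p/n)q^{-w}$. Lemma B1 gives the term $T_2$.

Since $|f_n|\le|n|^{1/2}$, these series are $O_p(|n|^{5/2})$ on $\operatorname{Re}w=-1$ and on $\operatorname{Re}w=2$, up to a power of $|w|$. By Phragmén–Lindelöf the same holds in between, away from the pole. So we may sum over $n$ when $\operatorname{Re}s\ge4$. This proves (ii) and the first part of (i).

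The first function of $m$ has mean zero. The mean of the second has modulus at most $|n|^{-1/2}|b(0,n)|$. By Lemma D1, the Euler factors of $\sum|b(0,n)|\,|n|^{-5/6}$ are at most
$$1+q^{-4/3}+q^{-5/3}+O(q^{-2}).$$
This gives the statement on the residue. Part (iii) is Theorem C1 summed over $m$. ∎

The coordinates attached to $(s',w')$ are
$$x'=2x+z-1,\qquad z'=3-3x-2z ,$$
and this substitution is an involution.

We record how (ii) is expressed in terms of $F^p$. Suppose that $\Omega\Xi\alpha$ is a Hecke character $\eta$ times a class character. Summing a class function over the generators of an ideal, modulo $U$, gives a combination of Hecke characters of order dividing $4$, unramified outside $S$. Hence the double sum in (ii) is a sum of boundedly many series
$$\sum_ua_u\,|u|^{-z}\,F^p(x,u,\eta'\chi_p^a),\qquad a_u=O(1),\tag{6}$$
each multiplied by $q^{z-1/2}$, $q^{-s}$ or $q^{z-1-s}$, according as $a=0$, $2$ or $3$. Here $\eta'$ runs over the finitely many quartic twists of $\eta$ which are unramified outside $S$.

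## F. A zero to the right of $3/4$ is never isolated

**Theorem F1:** Let $K$ contain $i$, and let $\eta_0$ be a Hecke character whose $L$-function has a zero of real part $\beta>3/4$. Let $1/2\le\theta<\beta-1/4$. Then there is a $j\ge0$ with the following property. For arbitrarily large $Q$, more than $Q^{1/4}$ characters in $\mathcal F_j$ with conductor of norm at most $Q$ have a zero in $\operatorname{Re}s>\theta$.

**Proof:** Suppose that this fails for every $j$. Let $\Theta$ be the supremum of the real parts of the zeros, over all characters in all the $\mathcal F_j$. Put
$$\Delta=\Theta-\theta-\tfrac14,\qquad A=3-\Delta,\qquad E=A\Theta+\tfrac14 .$$
Then $0<\Delta\le\Theta-3/4\le1/4$.

Choose $j$ and $\eta\in\mathcal F_j$ with a zero of real part greater than $\Theta-\Delta^3/75$. Choose $S$ for $\eta$ as in Lemma D2. Implied constants may depend on all these data and on $\varepsilon$, but not on $p$ or on the parameter $H$ below.

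*1. Good and bad frequencies.* Consider a series (6) with $\eta'$ in $\mathcal F_j$ or $\mathcal F_{j+1}$. Call $u$ *bad* if $L(x,\eta'\chi_p^a\bar\chi_u)$ has a zero in $\operatorname{Re}x>\theta$, and *good* otherwise. By (3) and (5),
$$\sum_{u\ \rm good}\big|\,|u|^{-z}F^p\big|\ll(q|x|)^\varepsilon\qquad(\operatorname{Re}x\ge\theta+\varepsilon,\ \operatorname{Re}z\ge1+\varepsilon).\tag{7}$$

Write a bad $u$ as $u_0v^4$ with $u_0$ free of fourth powers. Distinct $u_0$ give distinct characters. The conductor has norm $O(q|u_0|)$, and $O(|u_0|)$ if $a=0$. By our assumption, the $(-\frac14-\varepsilon)$-th powers of these norms have a bounded sum. Therefore
$$\sum_{u\ \rm bad}\big|\,|u|^{-z}F^p\big|\ll q^{1/4}(q|x|)^\varepsilon\qquad(\operatorname{Re}x\ge\Theta+\varepsilon,\ \operatorname{Re}z\ge\tfrac14+\varepsilon).\tag{8}$$
If $a=0$, the bound in (8) is $O(|x|^\varepsilon)$.

In both regions the terms are holomorphic and $\operatorname{Re}s>1/2$, so that $L(4s-1,\Omega^4)$ is holomorphic and bounded.

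*2. The integral.* Let $\Psi_p=\eta\bar\alpha\bar\gamma r_p$. It is a combination, with bounded coefficients, of the characters $\Omega=\eta\bar\alpha\xi$. We define $Z_p(s,w;1,\Psi_p)$ by linearity.

If $(\eta\bar\alpha)^4=|\cdot|^{4it}$, this defines $t$. Otherwise take $t=0$. Put
$$G=z\,e^{x^2+z^2}\,(s-it-\tfrac14)(s-it-\tfrac12)(s-it-\tfrac34),$$
and for large $H$ put
$$I_p=\iint\bar\epsilon_p\,q^{1/2-z}\,Z_p(s,w;1,\Psi_p)\;G\;H^{Ax+z}.$$
The integral is over $\operatorname{Re}(s,w)=(4,-1)$, against Lebesgue measure on the imaginary parts. All our changes of coordinates preserve that measure, and the Gaussian factor justifies the shifts of contour below.

Let $Y=H^{\Delta^2/8}$, and let $I$ be the mean of $I_p$ over the prime ideals with $Y<q\le2Y$. We evaluate $I$ in two ways.

*3. Direct evaluation.* Apply Theorem E1(ii).

Move the good frequencies to $\operatorname{Re}(x,z)=(\theta+\varepsilon,1+\varepsilon)$. Since
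$$E-(A\theta+1)=3\Delta-\Delta/4-\Delta^2\ge2\Delta,\tag{9}$$
they contribute $O(H^{E-\Delta})$ by (7).

Move the bad frequencies to $\operatorname{Re}(x,z)=(\Theta+\varepsilon,\frac14+\varepsilon)$. By (8), the terms coming from $T_2$ are
$$\ll q^{\operatorname{Re}(1/2-z-s)}\,q^{1/4}\,H^{E+O(\varepsilon)}\ll Y^{3/4-\Theta}H^{E+O(\varepsilon)}.$$

By the choice of $\Psi_p$, the terms coming from $T_1$ involve only the series
$$[\mathcal O^\times:U]\sum_{u\ \rm bad}(u/p)\,|u|^{-z}\,F^p(x,u,\eta).$$
For $p\nmid u$ we have $F^p=F\,(1+O(q^{-3/4}))$. Now take the mean over $p$. By (4), and (8) with $a=0$, the $u$ which are not fourth powers contribute $O(Y^{-1/9}H^{E+O(\varepsilon)})$.

The fourth powers are all bad, by the choice of $\eta$. For them the mean of $(u/p)$ is $1+O(Y^{-1/2}|u|^\varepsilon)$. By Lemma D2, what remains is a non-zero constant times
$$\iint L(4s-1,(\eta\bar\alpha)^4)\,\Gamma(1,z)\,\frac{L(4z,1)}{L(x,\eta)}\,P(x,z)\;G\;H^{Ax+z}.$$

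Move $z$ to $\operatorname{Re}z=\frac14-\frac\Delta6$. This keeps $\operatorname{Re}z\ge5/24$ and $\operatorname{Re}s>1/2$, so we cross only the pole of $L(4z,1)$ at $z=1/4$. The new integral is $O(H^{E-\Delta/6+O(\varepsilon)})$.

Both $Y^{3/4-\Theta}$ and $Y^{-1/9}$ are at most $Y^{-\Delta/3}=H^{-\Delta^3/24}$. For small $\varepsilon$ we obtain
$$I=H^{1/4}\int_{\operatorname{Re}x=2}\frac{R(x)}{L(x,\eta)}\,H^{Ax}\,dx+O(H^{E-\Delta^3/25}).\tag{10}$$
Here $R(x)$ is a non-zero constant times
$$\Gamma(1,\tfrac14)\;L(4x-2,(\eta\bar\alpha)^4)\;P(x,\tfrac14)\;G|_{z=1/4}.$$
It is holomorphic for $\operatorname{Re}x>3/4$, and it has no zero in $3/4<\operatorname{Re}x<1$.

*4. Evaluation through the functional equation.* Move the contour of $I_p$ along the path
$$\operatorname{Re}(s,w):\quad(4,-1)\ \to\ (4,W)\ \to\ (-3,W).$$
The factors of $G$ cancel all the poles on the way. Apply Theorem E1(iii). We now have $\operatorname{Re}s'=4$, and we move $w'$ to $\operatorname{Re}w'=-1$. This may cross a pole on $\operatorname{Re}w'=1$, to which we return.

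Apply Theorem E1(ii) in the primed variables. The product of the two new characters with $\alpha$ is $\eta^2\bar\alpha$ times a class character. As $\eta^2\bar\alpha\in\mathcal F_{j+1}$, the bounds (7) and (8) are available. In their regions $\operatorname{Re}s<1/2$, so the $c_{\xi,\xi'}(s)$ are holomorphic.

The exponent of $H$ is
$$Ax+z=3x'+z'-\Delta\,(2x'+z'-1).$$
There are three contributions. On each of the contours below, the powers of $q$ amount to $O(q^4)$.

- Move the good frequencies to $\operatorname{Re}(x',z')=(\theta+\varepsilon,1+\varepsilon)$. Up to $O(\varepsilon)$, the exponent is $3\theta+1-2\Delta\theta\le A\theta+1$. By (9) this is at most $E-2\Delta$.

- Move the bad frequencies to $\operatorname{Re}(x',z')=(\Theta+\varepsilon,\frac14+\varepsilon)$. Up to $O(\varepsilon)$, the exponent is $E-\Delta(\Theta-\frac34)\le E-\Delta^2$.

- The possible residue is an integral over $s'$, with $\operatorname{Re}z'=0$. By Theorem E1(i) we may move it to $\operatorname{Re}s'=1/3$. Indeed $G$ cancels the possible pole of $L(4s'-1,\bar\Omega^4)$, and the $c_{\xi,\xi'}(s)$ are holomorphic for $\operatorname{Re}s\le2/3$. Then $\operatorname{Re}x'=5/6$, and the exponent is
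$$\tfrac52-\tfrac23\Delta=E-3(\Theta-\tfrac34)+\Delta(\Theta-\tfrac23)\le E-2\Delta .$$

Since $q^4\ll H^{\Delta^2/2}$, we conclude that
$$I\ll H^{E-\Delta^2/3}.\tag{11}$$

*5. Conclusion.* By (10) and (11),
$$\int_{\operatorname{Re}x=2}\frac{R(x)}{L(x,\eta)}\,H^{Ax}\,dx\ll H^{A\Theta-\Delta^3/25}\qquad(H\to\infty).$$
For bounded $H$ the integral is $O(H^{2A})$. As $A\le3$, Mellin inversion shows that $R(x)/L(x,\eta)$ is holomorphic for $\operatorname{Re}x>\Theta-\Delta^3/75$.

But $L(x,\eta)$ has a zero in this half-plane. Its real part lies strictly between $3/4$ and $1$, so $R$ does not vanish there. This is a contradiction. ∎

**Corollary:** Let $K$ contain $i$, and let $\theta\ge1/2$. Suppose that, up to twists by $|\cdot|^{it}$, only finitely many Hecke characters of $K$ have a zero in $\operatorname{Re}s>\theta$. Then none has a zero in $\operatorname{Re}s>\theta+1/4$.

## G. The Lindelöf bound for sextic Gauss sums

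Now take $k=6$. Write $g^*$ and $D^*$ for the Gauss sums and Kubota series of the cubic symbol $(\cdot/\cdot)^{-2}$. For squarefree $n$,
$$g(1,n)\,\overline{g^*(1,n)}=\mu(n)\,\alpha(n)\,\gamma(n).\tag{12}$$
At a prime this is the relation between Gauss and Jacobi sums. It extends to all squarefree $n$ by (1).

The first step is to write the cubic Gauss sum as a short character sum.

**Lemma G1:** There are finitely many class functions $a_j$, cubic class characters $\xi_j$ and functions $G_j$ such that, for squarefree $n$ and $\sigma>1$,
$$\overline{g^*(1,n)}=|n|^{-1/4}\sum_ja_j(n)\int_{\operatorname{Re}w=\sigma}G_j(w)\,|n|^{w/2}\,D^*(w,n,\xi_j)\,dw .$$
The $G_j$ are holomorphic for $\operatorname{Re}w\ge1/2$ and decrease rapidly in vertical strips.

**Proof:** Integrate
$$e^{w^2}(w-\tfrac12)(w-\tfrac16)\,|n|^{w/2}\,D^*(w,n,\xi)$$
around the strip $1-\sigma\le\operatorname{Re}w\le\sigma$. The only pole is at $5/6$. By Theorem C2 its residue is a non-zero constant times $t_\xi(n)\,\overline{g^*(1,n)}\,|n|^{1/4}$.

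On the left edge apply Theorem C1 and replace $w$ by $1-w$. The power of $|n|$ becomes $|n|^{(1-w)/2+w-1/2}=|n|^{w/2}$, as on the right edge.

Finally multiply by $\overline{t_\xi(n)}\big/\sum_{\xi'}|t_{\xi'}(n)|^2$ and sum over $\xi$. ∎

Fix a Hecke character $\eta$, and let $\Omega$ run over the characters $\eta\bar\alpha\xi$. In $\operatorname{Re}s>1/2$ the series $D(s,m,\Omega)$ have at most one pole, at a common point $s_0$ of real part $2/3$. If there is none, put $s_0=2/3$.

Let $\kappa\ge0$. Consider the hypothesis that for each $\varepsilon>0$ there is a $B$ with
$$\sum_{\substack{|d|\le X\\ d\ \text{squarefree}}}\big|(s-s_0)\,D(s,d^4,\Omega)\big|\ll X^{1+\kappa+\varepsilon}\,|s|^B\qquad(\operatorname{Re}s\ge\tfrac12+\varepsilon).\tag{$L_\kappa$}$$
The Lindelöf bound for Kubota's series implies $(L_0)$.

**Theorem G2:** If $(L_\kappa)$ holds for these $\Omega$, then $L(x,\eta)\ne0$ for $\operatorname{Re}x>\frac34+\frac\kappa2$.

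**Proof:** Multiply Lemma G1 by $g(1,n)\,(\eta\bar\alpha\bar\gamma)(n)\,|n|^{-x}$ and sum over squarefree $n$, with $\operatorname{Re}x$ large. By (12), $1/L(x,\eta)$ is a finite linear combination of integrals
$$\int_{\operatorname{Re}w=\sigma}G_j(w)\;M(x+\tfrac14-\tfrac w2,\ w)\,dw,\tag{13}$$
where
$$M(s,w)=\sum_ng(1,n)\,\Omega(n)\,|n|^{-s}\,D^*(w,n,\xi_j).$$

We interchange the summations in $M$. For squarefree $n$, the moduli that occur in $D^*$ are the $ce^2$ with $c$ squarefree and prime to $n$, and $e\mid n$. The Gauss sum then has modulus $|e|^{1/2}$.

Write $n=en_1$. By (1) and reciprocity, $g(1,n)\,g^*(n,ce^2)$ depends on $n_1$ through
$$g(1,n_1)\,(e/n_1)\,(n_1/e)^5\,(n_1/c)^2=g(c^4,n_1)\,\xi_{c,e}(n_1),$$
with $\xi_{c,e}$ a class character. Put
$$N_r(d,\Omega)=\sum_{(n,r)=1}g(d^4,n)\,\Omega(n)\,|n|^{-s}.$$
Then, with $ce$ squarefree and $|a_{c,e}|\le1$,
$$M(s,w)=L(3w-\tfrac12,1)\sum_{c,e}a_{c,e}\,|c|^{-w}\,|e|^{1/2-2w-s}\,N_{ce}(c,\Omega\xi_{c,e}).\tag{14}$$

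Next we remove the coprimality condition. For $p\nmid rd$, formula (1) and the values of $g$ at prime powers give
$$N_r(d,\Omega)=N_{rp}(d,\Omega)+a\,q^{-s}\,N_{rp}(dp,\Omega\xi),$$
$$N_r(dp,\Omega)=N_{rp}(dp,\Omega)+a'\,q^{2-5s}\,N_{rp}(d,\Omega\xi'),$$
with $|a|=|a'|=1$ and class characters $\xi,\xi'$. As $\Omega$ varies this is a finite linear system. For $\operatorname{Re}s\ge1/2$ its matrix differs from the identity by a matrix of norm at most $q^{-1/2}$.

Invert it by the geometric series, one prime at a time. This writes $N_{ce}(c,\Omega)$ as a combination of the functions
$$N_1(d,\Omega\xi)=\frac{D(s,d^4,\Omega\xi)}{L(6s-2,\Omega^6)},\qquad d\mid ce .$$
The coefficients are holomorphic for $\operatorname{Re}s>1/2$, and they are
$$\ll|ce|^\varepsilon\prod_{p\mid c,\ p\nmid d}q^{-1/2}.$$

Two things follow.

- For $\operatorname{Re}w>1$ and $\operatorname{Re}s\ge\frac12+\varepsilon$, the series (14) is majorized by a constant times $\sum_{d,\xi}|d|^{\varepsilon-\operatorname{Re}w}\,|D(s,d^4,\Omega\xi)|$. By $(L_\kappa)$, the function $(s-s_0)M(s,w)$ is holomorphic, with polynomial growth, for $\operatorname{Re}s>1/2$ and $\operatorname{Re}w>1+\kappa$.

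- By Theorem C2 the residue of $D(s,d^4,\Omega)$ at $s_0$ is $O(|d|^{-1/3})$. So that of $N_{ce}(c,\Omega)$ is $O(|ce|^\varepsilon|c|^{-1/3})$. Hence the residue $R(w)$ of $M$ at $s_0$ is holomorphic and bounded for $\operatorname{Re}w\ge\frac23+\varepsilon$.

Write $M=M_0+R(w)/(s-s_0)$ in (13).

For $M_0$ take $\sigma=1+\kappa+\varepsilon$. The integral is holomorphic as long as $\operatorname{Re}x+\frac14-\frac\sigma2>\frac12$, that is, for $\operatorname{Re}x>\frac34+\frac{\kappa+\varepsilon}2$.

For the polar part, with $\operatorname{Re}x$ large, move the contour to $\sigma=\frac23+\varepsilon$. The integral is then holomorphic as long as $\operatorname{Re}x+\frac14-\frac\sigma2>\frac23$, that is, for $\operatorname{Re}x>\frac34+\frac\varepsilon2$.

So $1/L(x,\eta)$ is holomorphic for $\operatorname{Re}x>\frac34+\frac\kappa2$. ∎

A Hecke character of an arbitrary number field is treated by first adjoining $\sqrt{-3}$.

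## H. Notes

**A.** Weil's Hermitian form is the orthogonal sum of its components at the characters of the norm one idele classes. Each component is positive exactly when the corresponding Riemann Hypothesis holds. So the Corollary of section F says that, over a field containing $i$, a form with only finitely many indefinite components admits no zero to the right of $3/4$. Bombieri [Bo00] studied the form of $\zeta$ in the presence of finitely many exceptional zeros.

**B.** Double Dirichlet series which alternate the functional equations of Hecke and Kubota go back to Friedberg, Hoffstein and Lieman [FHL03]. Sawin and Whitehead [SW25] place such transformations in a Weyl groupoid. The series of [FHL03] uses the index $m$ in Kubota's series, and has $L$-functions in the numerator. The index $m^3$ puts them in the denominator. Auxiliary averages over primes, and the argument by contradiction with the supremum of the real parts, also appear in [OA26].

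**C.** The abscissa $3/4$ enters the proof of Theorem F1 in two ways. It is where the levels $3\beta+1/4$ and $3\theta+1$ meet when $\theta=1/2$. It is also where the line $z=1/4$ meets the fixed line $x+z=1$ of the symmetry. A different identity would be needed to go below it.

**D.** The convexity bound gives $(L_1)$. Any $\kappa<1/2$ would give a zero-free half-plane for all unitary characters, and any $\kappa<1/4$ would pass $7/8$. Over all indices, the Lindelöf bound on average comes from Rankin–Selberg theory (see [FDH26] for orders $3$ and $4$). The difficulty in $(L_0)$ is the restriction to fourth powers.
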